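# Configuration spaces of simply connected closed manifolds are homotopy invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homotopy equivalent simply connected closed smooth manifolds have homotopy equivalent configuration spaces of $k$ points, for every $k$. The equivalences are integral, and they respect permutations and the maps that forget points. The main ingredient is an unstable Adams conjecture for the little discs operad. We obtain it by combining Galois symmetry with a product formula for configuration spaces.

## 1. Introduction

For a manifold $M$ and a finite set $S$, let $\mathrm{Conf}_S(M)\subset M^S$ be the space of injections $S\to M$. The *homotopy invariance conjecture* asserts that, for simply connected closed $M$, the homotopy type of $\mathrm{Conf}_k(M)$ depends only on that of $M$. We prove it for smooth manifolds.

**Theorem A.** *Let $M$ and $N$ be homotopy equivalent simply connected closed smooth manifolds. Then*
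$$\mathrm{Conf}_k(M)\simeq \mathrm{Conf}_k(N)\qquad\text{for every }k.$$
*More precisely, $S\mapsto \mathrm{Conf}_S(M)$ and $S\mapsto\mathrm{Conf}_S(N)$ are equivalent as diagrams on the category of sets of size at most $k$ and injections. In particular, the unordered configuration spaces are homotopy equivalent.*

We make no claim about non-smoothable manifolds, or about compatibility of the equivalences as $k\to\infty$.

### Previous results

- Longoni and Salvatore [LS] showed that the statement fails without simple connectivity.
- For $k=2$, it was proved by Levitt [Le] for 2-connected manifolds, and by Schultz for simply connected smooth manifolds (see [I2]).
- For all $k$, it was known after looping [Le], after stabilization [AK, Kn, Mal], and for real homotopy types [CW, I1].
- The best integral result is Idrissi's [I2]. He proves Theorem A for $c$-connected manifolds when $2\le k\le c$. For arbitrary $k$ he proves invariance of the Postnikov truncation in degree $(\max(2,c)+1)(d-2)$, where $d=\dim M$. He also announces improvements for three and four points.

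### The local theorem

The main difficulty is infinitesimal: a homotopy equivalence need not preserve tangent bundles. Let $\mathrm{con}_K(V)$ be the configuration category of at most $K$ points in a vector space $V$. It carries the same information as the little discs operad of $V$ in arities at most $K$. For $K\ge2$ it determines the sphere $S(V)\simeq\mathrm{Conf}_2(V)$.

**Theorem B.** *Let $d\ge5$ and $K\ge2$. Let $\xi,\eta$ be oriented $d$-dimensional vector bundles over a finite complex $X$ of dimension at most $d-2$. Every orientation-preserving fibre homotopy equivalence $S(\xi)\to S(\eta)$ is induced, up to homotopy, by a fibrewise equivalence $\mathrm{con}_K(\xi)\to\mathrm{con}_K(\eta)$.*

### Method

Sections 3–4 deduce Theorem A from Theorem B by manifold calculus. We construct maps of configurations together with maps of their complements. The $r$th obstruction problem then has $(r(d-2)-1)$-connected fibres, and simple connectivity makes its base $r(d-2)$-dimensional. The use of complements follows ideas of Goodwillie–Klein [GK] and Tillmann–Weiss [TW].

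Sections 5–8 prove Theorem B. Wiltshire-Gordon [WG] showed that, if all collision patterns are recorded at once, the configuration spaces of a product are a derived convolution of those of the factors. See [BW2] for configuration categories. We construct a $p$-adic version of this convolution in which real and algebraic factors can be mixed.

The Galois symmetries of $\mathbb C^n$, and of $\mathbb R^3$ viewed as the cone on $\mathbb P^1$, then generate an $E_\infty$-space. We prove that it has homological stability of slope one. We also prove that it accounts, together with homeomorphisms, for all stable fibre homotopy equivalences.

The use of Galois symmetry comes from Sullivan's proof of the Adams conjecture [Su]. Galois actions on configuration categories and little discs appear in [BH, BHK, BCH]. The stability argument uses the method of $E_\infty$-cells [GKR].

**Conventions.** Limits, colimits and fibres are homotopical. A map is $c$-connected if all its fibres are $(c-1)$-connected. A cube is $c$-cartesian if the map from its initial vertex to the limit of the other vertices is $c$-connected.

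In dimensions at most 4, the manifolds in Theorem A are homeomorphic, by the classification of surfaces and the theorems of Perelman and Freedman. We therefore assume that they have dimension $d\ge5$.

## 2. Configuration categories

Let $P(S)$ be the poset of partitions of $S$, with finer partitions larger. The space $M^S$ is stratified over $P(S)$ by coincidence of coordinates.

The configuration category $\mathrm{con}(M)$ of [BW1] has objects $(S,x)$ with $x\in\mathrm{Conf}_S(M)$. A morphism $(S,x)\to(T,y)$ is a map $u:S\to T$ together with an exit path from $yu$ to $x$ in $M^S$. Thus $\mathrm{con}(M)$ is a full subcategory of the Grothendieck construction of $S\mapsto \mathrm{Exit}(M^S)^{op}$. Its projection to the category $\mathrm{Fin}$ of finite sets is conservative.

Write $\mathrm{con}_K(M)$ for the part with $|S|\le K$. Functors between configuration categories are always over $\mathrm{Fin}$. We use two standard facts.

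**(C1)** If $U=\coprod_tU_t$ is a union of disjoint open discs around the points $y_t$, then $y$ is terminal in $\mathrm{con}(U)$, and
$$\mathrm{con}(M)_{/y}\simeq\mathrm{con}(U)\simeq\textstyle\prod_t\mathrm{con}(T_{y_t}M).$$
See [BW1].

**(C2)** The category $\mathrm{con}(\mathbb R^d)$ is the one associated with the little discs operad $E_d$. On $K$-truncated operads that are contractible in arities 0 and 1, this association is fully faithful [We2, Theorem 3.1].

Write $\mathrm{Iso}_K(V,V')$ for the space of equivalences $\mathrm{con}_K(V)\to\mathrm{con}_K(V')$. It maps to the space $\mathrm{Eq}(S(V),S(V'))$ of homotopy equivalences.

**Lemma 2.1.** *Let $U=\coprod_{i=1}^rU_i$ be a union of $r\le K$ open discs with centres $x_i$. Evaluation at $x$ maps the space of functors $\mathrm{con}_K(U)\to\mathrm{con}_K(N)$ to $\mathrm{Conf}_r(N)$. The fibre over $y$ is*
$$\textstyle\prod_i\mathrm{Map}\big(\mathrm{con}_K(T_{x_i}U),\mathrm{con}_K(T_{y_i}N)\big).$$
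*This description is compatible with omitting components of $U$.*

*Proof.* By (C1), a functor taking $x$ to $y$ is the same as a functor to $\prod_i\mathrm{con}(T_{y_i}N)$ over $\mathrm{Fin}^r$. By conservativity, its $i$th component inverts the natural morphism $t\cap U_i\to t$ for every configuration $t$. That component is therefore determined by its restriction to $\mathrm{con}_K(U_i)$, and this restriction is arbitrary. ∎

Call such a functor *étale* if all $r$ local functors are equivalences. Equivalently, it induces equivalences on the slices over one-point configurations.

### Complements

Let $\mathrm{con}^+(M)$ be the pullback of $\mathrm{con}(M)$ along $S\mapsto S\sqcup\{*\}$. By (C1), forgetting the extra point is a right fibration $\mathrm{con}^+(M)\to\mathrm{con}(M)$. It classifies a presheaf $c_M$ with $c_M(x)\simeq M\setminus x$.

Forgetting points is cartesian transport along injections, and every morphism over an injection is cartesian. Hence a functor $\phi:\mathrm{con}_{k+1}(U)\to\mathrm{con}_{k+1}(N)$ induces a map $c_U\to\phi^*c_N$ of presheaves on $\mathrm{con}_k(U)$.

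### Completion

The Mayer–Vietoris sequence of homotopy groups, and the exactness properties of completion on finitely generated nilpotent groups [MP], give the following principle.

**(P)** Suppose a space is built by finitely many pullbacks from spaces whose components are nilpotent of finite type. Then each of its components is nilpotent of finite type. It maps by a $p$-completion to the corresponding component of the same construction on the $p$-completed spaces.

Let $H$ be the identity component of $\mathrm{Aut}(\mathrm{con}_K(\mathbb R^d))$. Define $H_p$ in the same way, using the levelwise $p$-completion of the nerve. Homeomorphisms act on configuration categories, so there are maps
$$SO(d)\to STop(d)\to H\to SG(d),$$
where $SG(d)$ consists of the degree one self-maps of $S^{d-1}$.

**Lemma 2.2.** *The homotopy groups of $H$ are finitely generated, and $BH\to BH_p$ is a $p$-completion.*

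*Proof.* By (C2), $H$ and $H_p$ are components of the truncated operadic mapping spaces $\mathrm{Map}_{\le K}(E_d,\mathcal P)$, for $\mathcal P=E_d$ and $\mathcal P=(E_d)^\wedge_p$.

Göppl and Weiss [GW] give a pullback square describing the extension of such a map from arity $k-1$ to arity $k$. An extension is a $\Sigma_k$-equivariant lift of a map
$$FM_d(k)\to\lim_{S\subsetneq\{1,\dots,k\}}\mathcal P(S)$$
to $\mathcal P(k)$, prescribed on $\partial FM_d(k)$. The Fulton–MacPherson space $FM_d(k)$ is a compact manifold with free $\Sigma_k$-action. So the mapping space is built from the spaces $\mathcal P(j)$ by finitely many pullbacks, naturally in $\mathcal P$. Apply (P). ∎

## 3. Making a homotopy equivalence injective at a point

Let $g:(W,\partial W)\to(W',\partial W')$ be a homotopy equivalence of pairs between compact simply connected smooth $d$-manifolds. Let $D,D'$ be closed discs in their interiors with $g(D)\subset D'$. Write $W^\circ,W'^\circ$ for the complements of the interiors of these discs.

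Define $\mathcal Q(g)$ to be the fibre over $g$ of
$$\mathrm{Map}_{\partial W}\big((W^\circ,\partial D),(W'^\circ,\partial D')\big)\longrightarrow\mathrm{Map}_{\partial W}\big((W^\circ,\partial D),(W',D')\big).$$
This is the space of ways to deform $g$ so that the centre of $D$ is the only preimage of its image. The resulting map $\partial D\to\partial D'$ has the same degree as $g$, so it is an equivalence.

**Proposition 3.1.**

(a) *The space $\mathcal Q(g)$ is $(d-3)$-connected.*

(b) *Suppose that $m\ge1$ boundary components of $W$, and the corresponding components of $W'$, are standard spheres. For $S\subset\{1,\dots,m\}$, let $g_S:W_S\to W'_S$ be obtained by capping off the spheres not in $S$. Then the cube $S\mapsto\mathcal Q(g_S)$ is $(m+1)(d-2)$-cartesian.*

*Proof.* **Step 1: reduction to the identity.** The pair $(W^\circ,\partial W)$ has homotopy dimension at most $d-1$, and $W'^\circ\to W'$ is $(d-1)$-connected. So $g|W^\circ$ lifts to $W'^\circ$ relative to $\partial W$. The disc $D'$ generates $\pi_d(W',W'^\circ)\cong\mathbb Z$, so the lift can be made to carry $\partial D$ into $\partial D'$, compatibly with the chosen homotopy. Thus $\mathcal Q(g)$ is nonempty.

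The resulting map $W^\circ\to W'^\circ$ is a homology equivalence of simply connected spaces. Composing with it reduces both assertions to the case $g=\mathrm{id}$. Write $\mathcal Q(W)$ for this case. It is a pointed space, functorial for codimension zero inclusions.

**Step 2: a tower.** For $z\in W^\circ$, let $\Phi_z$ be the fibre of $W^\circ\to W$ over $z$, pointed by $z$. For $z\in\partial D$, let $\Phi^0_z$ be the fibre of $\partial D\to D$. In terms of section spaces,
$$\mathcal Q(W)=\Gamma(W^\circ,\partial W;\Phi)\times_{\Gamma(\partial D;\Phi)}\Gamma(\partial D;\Phi^0).$$

Let $\Omega_z$ be the space of paths in $W$ from $z$ to $D$. Pull back the decomposition $W=W^\circ\cup_{\partial D}D$ along the path fibration at $z$. This identifies the cofibre of $\Phi_z\to *$ with $(\Omega_z)_+\wedge D/\partial D$. Hence, naturally in $z$ and $W$,
$$\Sigma^\infty\Phi_z\simeq\Sigma^{d-1}\Sigma^\infty_+\Omega_z.\tag{3.1}$$
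The same formula holds for $\Phi_z^0$, with a contractible path space.

Apply the Goodwillie tower of the identity fibrewise to $\Phi$ and $\Phi^0$. This is a tower of principal fibrations that converges on simply connected spaces. Its $n$th layer at $Y$ is $\Omega^\infty(\partial_n\wedge Y^{\wedge n})_{h\Sigma_n}$, where $\partial_n$ is $(1-n)$-connective [Go3, Jo]. We obtain a tower converging to $\mathcal Q(W)$, with layers $\Omega^\infty\mathbb D_n(W)$.

For a parametrized spectrum $E$, Poincaré duality gives
$$\Gamma(W^\circ,\partial W^\circ;E)\simeq\operatorname*{colim}_{z\in W^\circ}S^{-T_zW}\wedge E_z.$$
Apply this to $W^\circ$ and to a collar of $\partial D$. Together with (3.1), it gives
$$\mathbb D_n(W)\simeq\big(\partial_n\wedge(S^{d-1})^{\wedge n}\wedge(Z_n,\partial D)^{-TW}\big)_{h\Sigma_n}.\tag{3.2}$$
Here $Z_n=Z_n(W)$ is the space of points $z\in W^\circ$ with $n$ paths in $W$ from $z$ to $D$. The last factor is a relative Thom spectrum, with $\partial D$ included by constant paths. Nonequivariantly,
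$$Z_n\simeq\Phi\times(\Omega W)^{n-1}.$$

If $H_*(Z_n,\partial D)$ vanishes below degree $e$, then $\mathbb D_n(W)$ vanishes below degree
$$(n-1)(d-2)-1+e.\tag{3.3}$$
We may take $e=d$ for $n=1$, by (3.1), and $e=1$ for $n\ge2$. So all layers are $(d-2)$-connective, and their connectivity tends to infinity. This proves (a).

**Step 3: part (b), up to one degree.** Put $c=(m+1)(d-2)$. Choose a ball $B\subset W_\emptyset$ containing $D$ and all $m$ caps in its interior. Put $B_S=B\cap W_S$.

The Adams–Hilton model [AH] for $C_*(\Omega W_S)$ is obtained from that for $C_*(\Omega W)$ by freely adjoining one generator of degree $d-1$ for each $i\notin S$. The total cofibre of this cube is spanned by the words containing all $m$ new generators. It begins in degree $m(d-1)$, and in that degree it is spanned by words in these generators alone. The same description applies to tensor powers. Consequently:

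1. the total fibre of $\Sigma^\infty_+(\Omega W_\bullet)^j$ is $m(d-2)$-connective for every $j$;
2. for $j=1$, the inclusion $B_\bullet\subset W_\bullet$ is surjective on the homology of total fibres in degree $m(d-2)$.

The constant term $\partial D$ does not contribute to total fibres. So (3.3) applies to $\operatorname{tfib}\mathbb D_n(W_\bullet)$, with $e=m(d-2)+d-1$ for $n=1$ and $e=m(d-2)$ for $n\ge2$. This total fibre is therefore $c$-connective for $n\ne2$, and $(c-1)$-connective for $n=2$.

By these estimates and Step 2, the limits of the punctured cubes of layers are $(d-2)$-connective. Hence the limit of the punctured cube $\mathcal Q(W_\bullet)$ is connected. Moreover, $\operatorname{tfib}\mathcal Q(W_\bullet)$ is $(c-2)$-connected. It remains to show that its $\pi_{c-1}$ vanishes.

**Step 4: generators in the last degree.** Write $B_*=B_{\{1,\dots,m\}}$, and fix an interior point $z$ of $B_*^\circ$. Let $\Phi^{\ge2}_z$ be the fibre of $\Phi_z\to\Omega^\infty\Sigma^\infty\Phi_z$. Sections supported near $z$ give maps of cubes
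$$\Omega^d\Phi_z^{\ge2}(B_\bullet)\to\mathcal Q(B_\bullet)\to\mathcal Q(W_\bullet).\tag{3.4}$$

The composite is surjective on $\pi_{c-1}$ of total fibres. Indeed, on both sides only the quadratic layer contributes to that group. On this layer the map is induced by $(\Omega B_\bullet)^2\to Z_2(W_\bullet)$. Its composite with $Z_2(W_\bullet)\to\Omega W_\bullet$ is $(\alpha,\beta)\mapsto\alpha^{-1}\beta$. It is thus surjective on the bottom homology of total fibres, by item 2 above. Taking $\Sigma_2$-coinvariants preserves surjectivity.

The cube $\mathcal Q(B_\bullet)$ is split. To see this, join the caps to $\partial B$ by disjoint arcs avoiding $D$. Deleting a cap together with a neighbourhood of its arc gives a submanifold whose inclusion is an isotopy equivalence. This provides compatible sections in every direction of the cube. Hence $\pi_*\operatorname{tfib}\mathcal Q(B_\bullet)$ injects into $\pi_*\mathcal Q(B_*)$.

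Put $\Phi=\Phi_z(B_*)$. By (3.4), it now suffices to prove the following claim.

> If $w\in\pi_{c+d-1}\Phi$ is stably trivial and is killed by capping any one of the $m$ spheres, then $w$ maps to zero in $\pi_{c-1}\mathcal Q(B_*)$.

**Step 5: proof of the claim.** The space $B_*^\circ$ is equivalent to the wedge of its inner boundary spheres $b_0=\partial D,b_1,\dots,b_m$. The map $B_*^\circ\to B_*$ collapses $b_0$. Thus $\pi_*\Phi$ injects into $\pi_*B_*^\circ$. By [Gr], $\Phi$ is a wedge of spheres included by the Whitehead products
$$w_I=[b_{i_1},[\dots,[b_{i_l},b_0]\dots]],$$
one for each word $I$ in $1,\dots,m$.

Apply Hilton's theorem to this wedge. Since every capping kills $w$, only basic products involving all the letters $1,\dots,m$ occur in $w$. Such a product of $j$ of the classes $w_I$ has dimension at least $(j+m)(d-2)+1$. There are three cases.

- Products with $j\ge3$ have dimension greater than $c+d-1$ and do not contribute.
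- Products with $j=2$ contribute only their integer multiples.
- The summands with $j=1$ are in the stable range, since $c+d-1\le2c$.

As $w$ is stably trivial, it is an integer combination of products $[w_I,w_J]$. By the Jacobi identity and induction on the length of $I$, it is a sum of products $[b_i,v]$ with $0\le i\le m$ and $v\in\pi_*\Phi$.

For such a term, move $z$ into a collar of $b_i$. The map $\Omega^d\Phi\to\mathcal Q(B_*)$ then factors through the sections supported in that collar. So it factors through the looped fibre inclusion of the evaluation fibration
$$\Omega^{d-1}\Phi\to\Gamma(b_i;\Phi)\to\Phi.$$
The connecting homomorphism of this fibration is $v\mapsto\pm[b_i,v]$. This follows from Whitehead's theorem [Wh] for $\mathrm{Map}(S^{d-1},B_*^\circ)\to B_*^\circ$, by naturality and the injectivity of $\pi_*\Phi\to\pi_*B_*^\circ$. So each term maps to zero. ∎

## 4. Theorem B implies Theorem A

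Fix a homotopy equivalence $f:M\to N$ and an integer $k\ge1$, and put $K=k+1$. Let $M_0$ be $M$ with one point removed. By simple connectivity and Poincaré duality, $M_0$ is equivalent to a finite complex $X$ of dimension at most $d-2$.

Let $\mathcal O_k$ be the poset of open subsets of $M_0$ diffeomorphic to a disjoint union of at most $k$ open discs. For $U\in\mathcal O_k$, let $\mathcal F(U)$ be the space of the following data:

- an étale functor $\phi:\mathrm{con}_K(U)\to\mathrm{con}_K(N)$;
- a map $g:c_M\to\phi^*c_N$ of presheaves on $\mathrm{con}_k(U)$, extending the map $c_U\to\phi^*c_N$ induced by $\phi$;
- a homotopy from $g_\emptyset:M\to N$ to $f$.

This is an isotopy invariant presheaf with $\mathcal F(\emptyset)\simeq *$.

### The values of $\mathcal F$

Let $U$ have $r$ components, with centres $x$. On $\mathrm{con}_k(U)$, the presheaf $c_M$ is the pushout of $c_U$ along the map of constant presheaves $U\setminus x\to M\setminus x$. Since $x$ is terminal, an extension $g$ is determined by its value at $x$.

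By Lemma 2.1, a point of $\mathcal F(U)$ therefore consists of:

- a configuration $y\in\mathrm{Conf}_r(N)$ and elements $\lambda_i\in\mathrm{Iso}_K(T_{x_i}M,T_{y_i}N)$;
- a map between the complements of small open discs around $x$ and $y$, given on the boundary spheres by the $\lambda_i$;
- a homotopy to $f$ from the map $M\to N$ obtained by coning off.

The map of complements is automatically a homotopy equivalence, by the five lemma and simple connectivity. Omitting a component of $U$ corresponds to coning off one sphere.

For $S\subset\{1,\dots,r\}$, let $U_S$ be the corresponding union of components. Fix a point of $\mathcal F(U_{\{1,\dots,r-1\}})$. It gives maps of complements $g_S$ for $S\subset\{1,\dots,r-1\}$.

A point in the fibre of $\mathcal F(U_{S\cup\{r\}})\to\mathcal F(U_S)$ includes a point $y_r$ and a path from it to $g_S(x_r)$. This is a contractible choice. After making it, the fibre is
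$$\mathcal Q(g_S)\times_{\mathrm{Eq}(S^{d-1},S^{d-1})}\mathrm{Iso}_K(T_{x_r}M,T_{y_r}N),\tag{4.1}$$
naturally in $S$.

For $r\ge2$, Proposition 3.1(b) shows that this cube of fibres is $r(d-2)$-cartesian. This holds for every choice of the fixed point. By [Go2, Proposition 1.18],
$$S\mapsto\mathcal F(U_S)\ \text{ is }r(d-2)\text{-cartesian for }2\le r\le k.\tag{4.2}$$

### A compatible family

Put $T_r=\lim_{U\in\mathcal O_r}\mathcal F(U)$. We show that $T_k$ is nonempty, using Weiss's classification of homogeneous functors [We1, Theorem 8.5 and §9].

The space $T_1$ is the space of sections of a fibration over $M_0$ with fibres (4.1), for $r=1$. By Proposition 3.1(a), the fibration with fibres $\mathcal Q(f)$ has a section over $M_0\simeq X$. This section gives a fibre homotopy equivalence $S(TM)\to S(f^*TN)$ over $X$. Theorem B lifts it to configuration categories. Thus $T_1\ne\emptyset$.

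For $r\ge2$, each fibre of $T_r\to T_{r-1}$ is a space of sections over $\mathrm{Conf}_r(M_0)/\Sigma_r$, prescribed near the fat diagonal $\Delta$. The fibres of the relevant fibration are total fibres of the cubes (4.2). They are $(r(d-2)-1)$-connected.

Since $\mathrm{Conf}_r(M_0)$ is simply connected, their homotopy groups $\pi_j$ are $\Sigma_r$-modules. The obstructions to a section lie in
$$H^{j+1}_{\Sigma_r}(M_0^r,\Delta;\pi_j)\cong H^{j+1}_{\Sigma_r}(X^r,\Delta;\pi_j),\qquad j\ge r(d-2).$$
These groups vanish, because $\dim X^r\le r(d-2)$ and $\Sigma_r$ acts freely off $\Delta$. Hence $T_k\neq\emptyset$. Choose a point $(\phi,g)\in T_k$.

### Restoring the missing point

For $|S|\le k$ and $i\in S_+=S\sqcup\{*\}$, put
$$O_{S,i}(U)=\{x\in\mathrm{Conf}_S(M): x_s\in U\text{ for all }s\ne i\}.$$
Any two of these open sets intersect in $\mathrm{Conf}_S(U)$. Their union $O_S(U)$ is therefore the pushout of
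$$\mathrm{Conf}_S(U)\leftarrow S_+\times\mathrm{Conf}_S(U)\to\textstyle\coprod_{i\in S_+}O_{S,i}(U).$$
This description is natural in injections, with a forgotten index sent to $*$.

For $i\in S$, the space $O_{S,i}(U)$ is the total space of $c_M$ over $\mathrm{Conf}_{S\setminus i}(U)$. So $g$ maps it to $\mathrm{Conf}_S(N)$, extending $\phi$. We obtain maps $O_S(U)\to\mathrm{Conf}_S(N)$, natural in $U$ and $S$.

For $j\le k$ we have $\operatorname{colim}_{U\in\mathcal O_k}\mathrm{Conf}_j(U)\simeq\mathrm{Conf}_j(M_0)$, because the poset of those $U$ containing a given configuration is contractible. It follows that
$$\operatorname*{colim}_{U\in\mathcal O_k}O_S(U)\simeq O_S(M_0)=\mathrm{Conf}_S(M).$$
The last equality holds because at most one point of a configuration lies outside $M_0$.

We have constructed a map of diagrams $\mathrm{Conf}_S(M)\to\mathrm{Conf}_S(N)$. On a fibre of the Fadell–Neuwirth fibration $\mathrm{Conf}_j\to\mathrm{Conf}_{j-1}$, it is one of the maps of complements $g$, hence an equivalence. By induction on $j$, it is an equivalence for all $j\le k$. This proves Theorem A, assuming Theorem B. ∎

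## 5. A $p$-adic product formula and Galois symmetry

Fix a prime $p$. Put $q=3$ if $p=2$. Otherwise, let $q>1$ be an odd integer generating $(\mathbb Z/p^2)^\times$.

Let $\widehat{\mathcal S}$ be the $\infty$-category of $p$-profinite spaces. It is obtained from simplicial profinite sets by inverting continuous $\mathbb F_p$-cohomology isomorphisms [Mo, BHH]. Write $|Y|=\mathrm{Map}(*,Y)$. On completions of nilpotent spaces of finite type, this functor is fully faithful and gives the usual $p$-completion.

### Links

Let $P$ be a finite poset, and let $Y$ be a simplicial profinite set over its nerve. For a nonempty chain $\sigma\subset P$, define the *link*
$$L_\sigma Y=\operatorname*{colim}_{\tau}Y_\tau\in\widehat{\mathcal S}.$$
Here $\tau$ runs over the simplices of the nerve whose image contains $\sigma$, and $Y_\tau$ is the set of simplices over $\tau$.

If $\sigma=\{a_0<\dots<a_n\}$, the simplices with image exactly $\sigma$ form a cofinal copy of $(\Delta^{op})^{n+1}$. So $L_\sigma Y$ is the diagonal of a multisimplicial profinite set.

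Call a map over $P$ an *equivalence* if it is one on all links. For a map of posets $u:P\to P'$, write $u_!Y$ for $Y$ regarded as lying over $P'$. Then
$$L_{\sigma'}(u_!Y)\simeq\operatorname*{colim}_{u(\sigma)\supset\sigma'}L_\sigma Y,\qquad L_\sigma(Y\times Y')\simeq L_{\mathrm{pr}_1\sigma}Y\times L_{\mathrm{pr}_2\sigma}Y'.\tag{5.1}$$
The first formula is transitivity of Kan extensions. The second, for a product over $P\times P'$, is invariance of realization under edgewise subdivision. Thus pushforwards and products preserve equivalences.

### The Godement model

Let $X\to P$ be either a locally compact semialgebraic set with semialgebraic strata, or a stratified complex variety with its étale topology. In the second case we use only closed points. Consider the Godement monad on sheaves
$$\mathcal M=\prod_{a\in P}\mathcal M_a,\qquad \mathcal M_a\mathcal A=\prod_{x\in X_a}x_*x^*\mathcal A.$$

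Every element of the cosimplicial ring $\Gamma(X,\mathcal M^{\bullet+1}\mathbb F_p)$ satisfies $t^p=t$. So this is the ring of continuous $\mathbb F_p$-valued functions on a simplicial profinite set, which we call $\mathsf GX$.

In degree $n$ the ring is the product of the rings $\Gamma(X,\mathcal M_{a_0}\cdots\mathcal M_{a_n}\mathbb F_p)$. These vanish unless $a_0\le\dots\le a_n$. Hence $\mathsf GX$ lies over the nerve of $P$.

The construction is functorial for continuous stratified maps. For varieties it is also functorial for abstract isomorphisms of stratified schemes.

**Lemma 5.1.**

(a) *For a variety, $\mathsf G(X(\mathbb C))\to\mathsf G(X_{\acute et})$ is an equivalence.*

(b) *The map $\mathsf G(X\times X')\to\mathsf GX\times\mathsf GX'$ is an equivalence.*

(c) *Let $X_\alpha\to X$ be a diagram of proper semialgebraic maps over $P$, indexed by a finite poset. Suppose that the colimit of the fibres over each point is contractible. Then $\operatorname{hocolim}\mathsf GX_\alpha\to\mathsf GX$ is an equivalence.*

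(d) *For $X=(\mathbb R^d)^S$, the link $L_\sigma\mathsf GX$ is naturally the $p$-profinite completion of the space of exit simplices over $\sigma$.*

*Proof.* Put $t_a=Ri_{a*}i_a^*$, where $i_a$ includes the stratum $X_a$. The Godement resolution $\mathcal M_a^{\bullet+1}$ computes $t_a$. Therefore
$$H^*(L_\sigma\mathsf GX)=H^*(X;t_{a_0}\cdots t_{a_n}\mathbb F_p).\tag{5.2}$$

Part (a) follows from Artin's comparison theorem for derived direct images of constructible sheaves [SGA4, XVI.4].

For (b), it suffices by (a) to treat semialgebraic sets. Refine both stratifications to triangulations, and use the product cells on $X\times X'$. For these stratifications, $t_a$ carries a sheaf that is constant along the cell $a$ to a constant sheaf on its closure. By (5.2), all links on both sides are contractible. Now push forward using (5.1).

For (c), let $\pi_\alpha$ be the maps to $X$. By proper base change, $R\pi_{\alpha*}$ commutes with every $t_a$, and $\mathbb F_p\to\lim_\alpha R\pi_{\alpha*}\mathbb F_p$ is an equivalence on stalks. Apply (5.2).

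For (d), a family of exit simplices $|\Delta^n|\times|\Delta^j|\to X$ induces a map to $L_\sigma\mathsf GX$ from the top link of its source. That link is contractible, so this defines a natural comparison map.

Both sides satisfy descent along $X_{a_0}$. We may therefore replace $X$ by a conical neighbourhood of a point of $X_{a_0}$. If $n=0$, both sides are then contractible. If $n>0$, deleting $a_0$ from $\sigma$ changes neither side. Indeed, the cone point is initial in the exit path category, and the sections of a constructible complex on the cone equal its stalk there. Induct on $n$. ∎

### The convolution product

A *system* is a functor $Y$ on $\mathrm{Fin}^{op}$ with natural stratifications $Y(S)\to P(S)$. We consider systems of semialgebraic sets and continuous maps, of $\mathbb Q$-varieties, and of simplicial profinite sets.

Define $(Y\otimes Y')(S)=Y(S)\times Y'(S)$, stratified by common refinement of partitions. The systems $X^\bullet:S\mapsto X^S$ satisfy
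$$X^\bullet\otimes X'^\bullet=(X\times X')^\bullet.$$
An unstratified object $B$ gives a constant system, placed over the one-block partition.

Let $\mathcal C$ be the localization of profinite systems at the objectwise equivalences. By (5.1), it is symmetric monoidal. By Lemma 5.1(b), $\mathsf G$ induces symmetric monoidal functors $h$ from semialgebraic systems and from algebraic systems to $\mathcal C$. For algebraic systems we first extend scalars to $\mathbb C$.

By Lemma 5.1(a), $h(Y)\simeq h(Y(\mathbb C))$ for algebraic $Y$. The group $\mathrm{Aut}(\mathbb C)$ acts on the algebraic functor $h$ by monoidal natural automorphisms. Fix an element that acts on $p$-power roots of unity by $z\mapsto z^q$, and call it *the Galois automorphism*.

Put $e_n=h((\mathbb R^n)^\bullet)$. Define three $E_\infty$-spaces, graded by real dimension, which we call *rank*:
$$\mathbf E=\coprod_nB\mathrm{Aut}_{\mathcal C}(e_n),\qquad\mathbf O=\coprod_nB\big(O(n)^\wedge_p\big),\qquad\mathbf U=\coprod_nBU(n)^\wedge_p.$$
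The group $O(n)$ is completed componentwise. A tilde will denote a universal cover.

**Proposition 5.2.**

(a) *There are $E_\infty$-maps $\mathbf O\to\mathbf E\to\mathrm{Pic}(\mathbb S^\wedge_p)$ whose composite is the $J$-homomorphism. There is a map $\widetilde{\mathbf E}_d\to BH_p$ under $BSO(d)$ and over $BSG^\wedge_p$.*

(b) *There is a rank-preserving $E_\infty$-automorphism $\psi$ of $\mathbf U$, and an $E_\infty$-homotopy from $\mathbf U\to\mathbf O\to\mathbf E$ to its composite with $\psi$. The track $\gamma\in\pi_1\mathbf E_2$ of the base point of $BU(1)$ acts on the sphere with degree $q$.*

(c) *There is a pointed automorphism $\psi$ of $BSO(3)^\wedge_p$, and a free homotopy from $BSO(3)^\wedge_p\to\mathbf E_3$ to its composite with $\psi$. The track of the base point is $\gamma\oplus\mathrm{id}_{\mathbb R}$. On the subgroup $\mu_{p^\infty}\rtimes C_2\subset O(2)\subset SO(3)$, the map $\psi$ is induced by $z\mapsto z^q$.*

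*Proof.* **(a)** We first turn group actions into $E_\infty$-maps. For $B\in\widehat{\mathcal S}$, let $\mathcal C_B$ be the symmetric monoidal category with the objects of $\mathcal C$ and with morphisms the maps $B\otimes Y\to Y'$.

The linear actions of the groups $GL_n$ give a map of presheaves of $E_\infty$-spaces
$$\textstyle\coprod_n\mathrm B\,\mathrm{Hom}(-,GL_n)\longrightarrow\mathcal C_{h(-)}^{\simeq},$$
on semialgebraic sets or on varieties. Left Kan extension along $h$ preserves representables and colimits. It preserves finite products because $h$ does. By adjunction and evaluation at a point, we obtain an $E_\infty$-map
$$\textstyle\coprod_nB|h(GL_n)|\to\mathcal C^\simeq.\tag{5.3}$$
The construction is natural in $h$. For the groups $GL_n(\mathbb R)$, it gives $\mathbf O\to\mathbf E$.

Next, send a profinite system $Y$ to the quotient of $Y(\{1,2\})$ by its part over the discrete partition. This functor takes $\otimes$ to the smash product, because two points of a product are distinct exactly when they differ in one of the factors. It sends $h(V^\bullet)$ to the completed sphere $S^V$. This gives the map to $\mathrm{Pic}(\mathbb S_p^\wedge)$.

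Finally, by Lemma 5.1(d), the spaces $|L_\sigma e_d(S)|$ form the levelwise $p$-completion of the nerve of $\mathrm{Exit}((\mathbb R^d)^S)$, naturally in $S$. The spaces in these nerves are products of Euclidean configuration spaces, and so are those in the nerve of $\mathrm{con}(\mathbb R^d)$. They are simply connected and of finite type. Completion therefore preserves the pullbacks expressing the Segal conditions and the Grothendieck construction.

Thus $\mathrm{con}_K(\mathbb R^d)^\wedge_p$ is recovered functorially from $e_d$, compatibly with linear maps and with the sphere. This gives $\widetilde{\mathbf E}_d\to BH_p$.

**(b)** Apply (5.3) to the algebraic groups $GL_n$ acting on $\mathbb A^n$. By Lemma 5.1(a), the result is $\mathbf U\to\mathbf O\to\mathbf E$. The Galois automorphism of $h$ gives $\psi$ and the homotopy. It acts on $h(\mathbb G_m)=K(\mathbb Z_p,1)$ by multiplication by $q$.

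**(c)** We view $\mathbb R^3$ as the open cone on $\mathbb P^1(\mathbb C)$. For a profinite system $Y$, define
$$(CY)(S)=\operatorname*{hocolim}_{T\subset T'\subset S}\ \mathsf G\big([0,\infty)^T\big)\times Y(T').$$
The diagram is covariant in $T$, by extension by zero, and contravariant in $T'$. It is stratified as follows. Two indices are equivalent if both have radius zero, or if they have the same positive radius and are equivalent in $Y(T')$. Taking preimages of subsets makes $CY$ a system. The functor $C$ preserves equivalences and commutes with products with constant systems.

The polar coordinate maps $[0,\infty)^T\times(S^2)^{T'}\to(\mathbb R^3)^S$ are proper. Consider a point whose nonzero coordinates are indexed by $T_0$. Its fibre is $(S^2)^{T'\setminus T_0}$ if $T_0\subset T$, and is empty otherwise. Projection to $T'$ is cofinal, and $T'=T_0$ is then terminal. So the colimit of these fibres is a point.

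Lemma 5.1(a)–(c) now gives
$$Ch((\mathbb P^1)^\bullet)\simeq e_3.\tag{5.4}$$
The same argument works with a semialgebraic parameter space, naturally for families of homeomorphisms of $S^2$. Thus (5.4) is equivariant for $h(PGL_2)\simeq h(SO(3))$.

The Galois automorphism acts on the left side of (5.4) together with its $h(PGL_2)$-action. This gives $\psi$ and the homotopy. The formula on $\mu_{p^\infty}\rtimes C_2$ is the Galois action on the Möbius transformations $w\mapsto zw^{\pm1}$.

The term $T=T'=S$ gives a Galois-equivariant map
$$h((\mathbb A^1)^\bullet)\otimes h((0,\infty)^\bullet)\to Ch((\mathbb P^1)^\bullet).$$
Under (5.4), it is induced by an open embedding $\mathbb C\times\mathbb R\to\mathbb R^3$, which we may take to preserve orientation. That embedding is isotopic to the identity, and $h$ takes isotopies to homotopies. This identifies the track of the base point with $\gamma\oplus\mathrm{id}_{\mathbb R}$. ∎

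## 6. Stability

We now impose the homotopies of Proposition 5.2 universally. Let $\iota:\mathbf U\to\mathbf O$ be realification. Let $\mathbf R'$ be the coequalizer of $\iota$ and $\iota\psi$ in $E_\infty$-spaces. Equivalently, it is the pushout of
$$\mathbf O\xleftarrow{\ \iota+\iota\psi\ }\mathbf U\times\mathbf U\xrightarrow{\ +\ }\mathbf U.$$
It maps to $\mathbf E$, and the loop $\gamma$ lifts canonically to $\mathbf R'_2$.

Let $\mathbb T$ be the mapping torus of $\psi$ on $BSO(3)^\wedge_p$, and put $\mathbb T_0=BSO(3)^\wedge_p\vee S^1\subset\mathbb T$. Since $BSO(3)^\wedge_p$ is simply connected, $\mathbb T$ is obtained from $\mathbb T_0$ by attaching cells of dimension at least 3.

Proposition 5.2(c) gives a map $\mathbb T\to\mathbf E_3$ and a lift of its restriction to a map $\mathbb T_0\to\mathbf R_3'$. Let $\mathbf R$ be the $E_\infty$-pushout of
$$\mathbf R'\leftarrow\mathrm{Free}(\mathbb T_0)\to\mathrm{Free}(\mathbb T).$$
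We have $E_\infty$-maps $\mathbf O\to\mathbf R\to\mathbf E$. Each rank $\mathbf R_n$ is connected. Put $\mathbf R_\infty=\operatorname{colim}_n\mathbf R_n$, the colimit along addition of a trivial line.

**Proposition 6.1.** *For $n\ge3$, we have $\pi_1\mathbf R_n\cong\mathbb Z/2\times\mathbb Z$, compatibly with stabilization. The space $\mathbf R_\infty$ is the identity component of the group completion of $\mathbf R$. The map*
$$(\widetilde{\mathbf R}_d)^\wedge_p\to(\widetilde{\mathbf R}_\infty)^\wedge_p$$
*is $(d-1)$-connected.*

*Proof.* **Fundamental groups.** Cells of dimension at least 3 do not affect $\pi_1$, so we may work with $\mathbf R'$. It is the realization of a cyclic bar construction $[l]\mapsto\mathbf O\times\mathbf U^l$. Hence $\pi_1\mathbf R'_n$ is generated by a reflection $\rho$ and the tracks of the base points of the spaces $BU(j)$.

The $j$th track is $\gamma^{\oplus j}$. This equals $\gamma^j$, because permutations of two-dimensional blocks lie in $SO(n)$. For $n\ge3$, the elements $\rho$ and $\gamma$ commute, since they can be placed in different summands. Their degrees in $\mathbb Z_p^\times$ are $-1$ and $q$, so there are no further relations.

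The map from $\mathbf R_\infty$ to the identity component of the group completion is acyclic [RW]. Since $\pi_1\mathbf R_\infty$ is abelian, it is an equivalence.

**Homology of the universal covers.** Let $\Pi$ be the fundamental Picard groupoid of the group completion. For a space $Z$ over $\Pi$, let
$$C(Z)\in\mathrm{Fun}(\Pi,D(\mathbb F_p))$$
be the chains on its fibres. This functor preserves colimits and is symmetric monoidal for Day convolution. In rank $n\ge3$, the value of $C(\mathbf R)$ is $C_*(\widetilde{\mathbf R}_n;\mathbb F_p)$.

Say that an object has *bound $b$* if its homology in rank $n$ vanishes in degrees less than $n+b$. Bounds add under tensor products, and they are preserved by colimits and extensions. Write $C(Z)/s$ for the cofibre of stabilization. We claim that $C(\mathbf R)/s$ has bound $-1$.

First, $C(\mathbf O)/s$ has bound 0, because $\mathbf O_{n-1}\to\mathbf O_n$ is $(n-1)$-connected.

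Second,
$$C(\mathbf R')/s\simeq C(\mathbf O)/s\otimes_{C(\mathbf U\times\mathbf U)}C(\mathbf U).$$
The components of $\mathbf U$ are simply connected, so $\mathbf U\to\Pi$ factors through $\pi_0\mathbf U$. We can therefore construct a minimal cell structure for $C(\mathbf U)$ over $C(\mathbf U\times\mathbf U)$ using ordinary rank-graded chains.

The ring $H_*(\mathbf U;\mathbb F_p)$ is polynomial on generators of rank 2 and degrees $0,2,4,\dots$. By the Koszul resolution,
$$\mathrm{Tor}^{H_*\mathbf U\otimes H_*\mathbf U}(\mathbb F_p,H_*\mathbf U)=\Lambda(\varepsilon_0,\varepsilon_1,\dots),$$
where $\varepsilon_i$ has rank 2 and total degree $2i+1$. The cells occur only in bidegrees where this exterior algebra is nonzero.

Only $\varepsilon_0$ has degree less than its rank. The difference is 1, and $\varepsilon_0$ occurs at most once in each monomial. Thus every cell has bound $-1$, and so does $C(\mathbf R')/s$.

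Third, $C(\mathbf R)/s$ has the usual filtration for a free $E_\infty$-pushout. Its quotients are
$$C(\mathbf R')/s\otimes\big(C(\mathbb T,\mathbb T_0)^{\otimes l}\big)_{h\Sigma_l}.$$
The object $C(\mathbb T,\mathbb T_0)$ lies in rank 3 and degrees at least 3, so it has bound 0. This proves the claim.

It follows that $H_j(\widetilde{\mathbf R}_{n+1},\widetilde{\mathbf R}_n;\mathbb F_p)=0$ for $j<n$ and $n\ge3$. Hence $H_j(\widetilde{\mathbf R}_\infty,\widetilde{\mathbf R}_d;\mathbb F_p)=0$ for $j<d$. The relative Hurewicz theorem for simply connected $p$-complete spaces finishes the proof. ∎

## 7. Realizing stable fibre homotopy equivalences

Propositions 5.2 and 6.1 factor the $J$-homomorphism through infinite loop maps
$$BSO^\wedge_p\to(\widetilde{\mathbf R}_\infty)^\wedge_p\to BSG^\wedge_p.$$
Let $\mathcal G$ be the fibre of the first map. It has an infinite loop map to $(G/O)^\wedge_p$.

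Call a class in $[Z,(G/O)^\wedge_p]$ *realizable* if it lifts to $\mathcal G$. The realizable classes form a $\mathbb Z_p$-submodule. They are preserved by stable maps in $Z$, and in particular by transfers.

**Proposition 7.1.** *For a finite complex $X$, every class in $[X,(G/O)^\wedge_p]$ is the sum of a realizable class and a class coming from $[X,STop]$.*

We use the following classical theorems.

1. **Becker [Be].** Let $\lambda$ be the standard bundle over $BO(2)$. There is a stable map $t:BO\to BO(2)$ such that $t^*(\lambda-2)$ is the universal class.
2. **Sullivan; see [MM, Chapter 5].** At $p$, there are a map $\mathrm{cok}J\to SG$ and a lift $\beta_0:BSO\to G/O$ of $\psi^q-1$ that together give an equivalence $BSO\times\mathrm{cok}J\simeq G/O$. For odd $p$, the composite $\mathrm{cok}J\to SG\to G/Top$ is $p$-locally null.
3. **Priddy [Pr].** There is a map $BD_8\to SG$, with $D_8$ dihedral of order 8, whose infinite loop extension $\Omega^\infty\Sigma^\infty BD_8\to SG$ has a 2-local section. Here $SG$ has its multiplicative infinite loop structure.
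4. **The Segal and Sullivan conjectures [Ca1, Ca2].** For a finite 2-group $L$, the 2-complete stable cohomotopy ring $\pi^0(BL)$ is $A(L)\otimes\mathbb Z_2$, where $A(L)$ is the Burnside ring. For a finite $L$-complex $Y$, we have $(Y^\wedge_2)^{hL}\simeq(Y^L)^\wedge_2$.
5. **Tornehave; see [Ya].** Every unit in the Burnside ring of a finite 2-group is the equivariant degree of $-1$ on a real representation.

*Proof.* **The Galois class.** Let $\zeta$ be the standard bundle over $BSO(3)$. The map $\mathbb T\to\mathbf R_3$ is a free homotopy from $\zeta$ to $\psi^*\zeta$. It induces a fibre homotopy equivalence $\theta$ of their completed sphere bundles, of degree $q$.

Subtract the track of the base point in $\mathbf R_\infty$, and lift to the universal cover. We obtain a realizable class
$$\alpha\in[BSO(3),(G/O)^\wedge_p].$$
It is represented by $\theta/q$, and it lifts $\psi^*\zeta-\zeta$.

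The restriction of $\zeta$ to $BO(2)$ is $\lambda+\det\lambda$. The map $B(\mu_{p^\infty}\rtimes C_2)\to BO(2)$ is a mod $p$ homology equivalence. Since $q$ is odd, Proposition 5.2(c) shows that $\alpha|BO(2)$ lifts $(\psi^q-1)(\lambda-2)$.

The Adams operation $\psi^q$ is stable after $p$-completion. So by (1), $\beta=t^*(\alpha|BO(2))$ restricts to a realizable lift of $\psi^q-1$ on $BSO$. The difference $\beta-\beta_0$ comes from $SG^\wedge_p$.

**Odd primes.** The homotopy groups of $SG$ are finite, and those of $BSO^\wedge_p$ are torsion-free. So we can replace $\beta_0$ by $\beta$ in the splitting (2). Modulo realizable classes, every class therefore comes from $\mathrm{cok}J$.

Such a class comes from a $p$-primary element of the finite group $[X,SG]$. Its image in $[X,G/Top]$ is $p$-primary and vanishes $p$-locally, so it is zero. The element therefore comes from $[X,STop]$.

**The prime 2.** By (2), every class comes from $SG^\wedge_2$ modulo realizable classes. By (3), it suffices to show that every map $BD_8\to SG^\wedge_2$ has realizable image. By (4), these maps are the units of augmentation 1 in $A(D_8)\otimes\mathbb Z_2$.

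For such a unit $v$ and a subgroup $L\le D_8$, let $v_L\in\mathbb Z_2^\times$ be its mark, that is, its degree on $L$-fixed points. Define $\epsilon(v)(L)\in\mathbb Z_2$ by
$$v_L=\pm3^{\epsilon(v)(L)}.$$
Let $\mathcal E$ be the $\mathbb Z_2$-module of functions spanned by the constants and by the $\epsilon(v)$ for which $v$ has realizable image. We show that $\mathcal E$ contains every function on conjugacy classes of subgroups. Brackets will denote indicator functions.

Embed $D_8$ in $SO(3)$ as $\mu_4\rtimes C_2$. The automorphism $z\mapsto z^3$ is inner on this group. So $\theta$ restricts to a Borel $D_8$-equivariant self-equivalence of $(S^2)^\wedge_2$ of degree 3.

By the Sullivan conjecture, this is a genuinely equivariant self-equivalence of the completed sphere. Every nontrivial subgroup has fixed set $S^0$ or $\emptyset$. The marks of its stabilization are therefore 3 at the trivial subgroup and $\pm1$ elsewhere. Dividing by 3 gives a unit $v_0$ that maps to $\alpha|BD_8$, with
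$$\epsilon(v_0)(L)=[L=1]-1.$$

Every quotient $D_8/L_0$ embeds in $D_8$. Pulling back $v_0$ shows that $[L\le L_0]\in\mathcal E$ for each of the six normal subgroups $L_0$.

Now let $V$ be either Klein four-subgroup. Transfer in $SG$ is multiplicative induction. Its mark at $L$ is the product, over the double cosets $LgV$, of the marks at $g^{-1}Lg\cap V$. So the transfer of $v_0|V$ has exponent function
$$2[L=1]+[\,|L|=2\text{ and }L\not\le V\,]-1-[L\le V].$$
Thus $\mathcal E$ contains the indicator of each of the two conjugacy classes of non-normal subgroups. These two functions and the previous six form a unitriangular basis.

Given any $v$, we can therefore divide by a unit with realizable image so that $\epsilon(v)$ is constant. Evaluating at $L=1$ shows that the constant is zero, so all marks are $\pm1$. The mark homomorphism has cokernel of 2-power order, so $v$ is now a unit of $A(D_8)$. By (5), it comes from a linear automorphism and maps to zero in $G/O$. ∎

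## 8. Proof of Theorem B

The bundles give two maps $\xi,\eta:X\to BSO(d)\to BH$. The given fibre homotopy equivalence $a$ is a homotopy between their images in $BSG(d)$. We must lift this homotopy to $BH$.

The maps $BSG(d)\to BSG$ and $BSTop(d)\to BSTop$ are $d$-connected [Ha, KS]. Since $\dim(X\times I^2)\le d$, it suffices to lift the image of $a$ in $BSG$.

Using $a$, regard $\xi$ and $\eta$ as two points of the space $\Lambda$ of lifts to $BH$ of a single map $X\to BSG$. We must show that they lie in the same component.

**Reduction to one prime.** By Lemma 2.2, $BH\to BSG$ is a map of simply connected spaces of finite type. Its Moore–Postnikov tower is principal, with finitely generated groups $\pi_n$. The $p$-completion of this tower is the tower of $BH_p\to BSG^\wedge_p$.

Let $\Lambda_n$ be the space of lifts to the $n$th stage. If the two lifts lie in the same component of $\Lambda_{n-1}$, their difference at the next stage lies in the finitely generated abelian group
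$$\operatorname{coker}\big(\pi_1\Lambda_{n-1}\to H^n(X;\pi_n)\big).$$
By (P), the corresponding group for the completed tower is the $p$-completion of this one. A finitely generated abelian group injects into the product of its $p$-completions. Only finitely many stages matter, so by induction it suffices to lift $a$ to $BH_p$ for each prime $p$.

**The lift at $p$.** The equivalence $a$ defines a class $\nu(a)\in[X,(G/O)^\wedge_p]$.

Every element of $[X,STop]$ is represented by an automorphism of $\xi$ as a topological $\mathbb R^d$-bundle. Such an automorphism acts on $\mathrm{con}_K(\xi)$, so composing $a$ with it does not change the lifting problem. By Proposition 7.1, we may therefore assume that $\nu(a)$ is realizable.

This means that $a$ lifts to a homotopy from $\xi$ to $\eta$ in $(\widetilde{\mathbf R}_\infty)^\wedge_p$. Since $\dim(X\times I)\le d-1$, Proposition 6.1 compresses this homotopy into $(\widetilde{\mathbf R}_d)^\wedge_p$, relative to its ends.

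The space $BH_p$ is $p$-complete, so the composite
$$\widetilde{\mathbf R}_d\to\widetilde{\mathbf E}_d\to BH_p$$
extends over $(\widetilde{\mathbf R}_d)^\wedge_p$. By Proposition 5.2(a), the extension is a map under $BSO(d)$ and over $BSG^\wedge_p$. It carries the compressed homotopy to the required lift of $a$.

This proves Theorem B, and with it Theorem A. ∎
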